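\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cb}[1]{\textcircled{\scriptsize #1}}
\newcommand{\step}[2]{\par\smallskip\noindent\cb{#1}\ \textbf{#2.}\ }

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Generic Solvability of the Willmore Dirichlet Problem\\ without Smallness Conditions}
\author{Claude}
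\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Willmore surfaces in $\R^3$ with prescribed boundary curves and prescribed conormals. Fix a compact connected oriented surface, of any genus and with any positive number of boundary components, and a regular homotopy class of its immersions. For $0<\alpha<1/2$, consider the $C^{1+\alpha}$-closure of the smooth boundary data compatible with this class. We prove that every datum in an open and dense subset is spanned by a compact Willmore immersion in the given class, free of branch points. No smallness, symmetry or energy condition is imposed. Generic data span infinitely many such immersions, and their union is dense in $\R^3$. The same statements hold in the $C^\infty$-topology on the set of smooth data for which an explicit boundary potential has a nondegenerate critical point. Known examples show that some data must be excluded. The proof combines minimal surfaces with planar ends with a perturbation argument in weighted H\"older spaces.
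\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact oriented surface and $f\colon\Sigma\to\R^3$ an immersion with unit normal $N$. Its Willmore energy is
\[
\W(f):=\frac14\int_\Sigma H^2\,dA,
\]
where the mean curvature $H=\kappa_1+\kappa_2$ is normalized by $\Delta_f f=HN$. This functional arose in the theory of elastic plates and later in conformal geometry. Its critical points, the Willmore immersions, solve the quasilinear fourth-order equation
\begin{equation}\label{eq:E}
\E(f):=\Delta_fH+2H\Big(\frac14H^2-\mathcal K\Big)=0,
\end{equation}
where $\mathcal K$ is the Gaussian curvature. The equation is invariant under M\"obius transformations. Hence every M\"obius image of a minimal surface is a solution.

For closed surfaces, smooth minimizers exist in every genus \cite{Si,BK}, and the Willmore spheres were classified by Bryant \cite{Br1}. Much less is known about the Dirichlet problem, in which the boundary and the tangent planes along it are prescribed. Nitsche \cite{Ni} solved it for graphs with data that are small in $C^{4+\alpha}$. Gulyak \cite{Gu} reduced the requirement to smallness in $C^{1+\alpha}$ by working in weighted spaces.

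For data of arbitrary size, the available solutions are generalized ones. Those of Sch\"atzle \cite{Sc} may have branch points and may pass through infinity. Deckelnick, Grunau and R\"oger \cite{DGR} minimize a relaxed functional in $BV$. See also \cite{NP} for varifolds and \cite{DPR} for discs with an area constraint. Classical solutions have been obtained under rotational symmetry \cite{DFGS}, where they need not be unique \cite{Ei}, and below energy thresholds \cite{Sc}. The most recent result of the latter kind is due to Blatt and Schlierf \cite{BS}. It treats genus zero and requires a competitor whose energy is at most $4\pi$ and satisfies further bounds depending on the data.

\subsection{Parametric Setting}

From now on $\Sigma$ is compact, connected and oriented, with $\partial\Sigma\neq\emptyset$ and interior $\mathring\Sigma$. A \emph{clamped datum} is a pair $D=(\gamma,\nu)$, where $\gamma\colon\partial\Sigma\to\R^3$ is an immersion and $\nu\colon\partial\Sigma\to S^2$ is orthogonal to $\gamma'$. The \emph{trace} of a $C^1$-immersion $f$ is the datum $\Tr f:=(f|_{\partial\Sigma},\nu_f)$, where $\nu_f$ is the outer unit conormal. We consider the problem
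\begin{equation}\label{eq:W}
\E(f)=0\ \text{ in }\mathring\Sigma,\qquad \Tr f=D\ \text{ on }\partial\Sigma. \tag{W}
\end{equation}
By a solution we always mean an immersion of all of $\Sigma$ into $\R^3$. Thus branch points, in the interior or on the boundary, and points at infinity are excluded.

An obvious necessary condition is that $D$ be the trace of some immersion. We therefore fix a regular homotopy class $\Hc$ of immersions $\Sigma\to\R^3$ and put
\[
\D^\infty:=\{\Tr f : f\in\Hc\cap C^\infty(\Sigma)\},
\]
with the $C^\infty$-topology. For $\alpha\in(0,1)$, let $\D^\alpha$ be the closure of $\D^\infty$ in the set of all clamped data of class $C^{1+\alpha}\times C^\alpha$, with the topology of this norm. It contains the trace of every $C^{1+\beta}$-immersion in $\Hc$ with $\beta>\alpha$. Both $\D^\infty$ and $\D^\alpha$ are Baire spaces; see Subsection~\ref{ss:spaces}. The data may be arbitrarily large, and $\gamma$ may be knotted.

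Problem \eqref{eq:W} is not solvable for every $D\in\D^\infty$. The unit circle with the conormal $\nu(x)=-x$ bounds embedded discs, but no smooth Willmore disc in $\R^3$. This follows from a theorem of Dall'Acqua \cite{Da}, as observed in \cite{BS}. Moreover, by Palmer's theorem \cite{Pa}, a circle with a constant contact angle bounds at most one Willmore disc. The natural question is thus the following.

\medskip
\noindent\emph{\textbf{Question:} Is the topological condition the only obstruction to solving \eqref{eq:W}, apart from an exceptional set of data?}

\subsection{Main Results and Ideas}

We answer this question affirmatively in the low-regularity class considered in \cite{Gu}. For an open set $U\subset\R^3$ we write $\W(f;U):=\frac14\int_{f^{-1}(U)}H^2\,dA$.

\begin{thm}\label{thm:main}
Let $\Sigma$ and $\Hc$ be as above, and let $\alpha\in(0,\frac12)$.
\begin{enumerate}
\item[(a)] There is an open and dense set $\Oc\subset\D^\alpha$ such that, for every $D\in\Oc$, problem \eqref{eq:W} has a solution $f\in\Hc$ of class $C^{1+\alpha}(\Sigma)\cap C^\infty(\mathring\Sigma)$. If $D\in\Oc$ is smooth, then $f$ can be chosen in $C^\infty(\Sigma)$.
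\item[(b)] For every $D=(\gamma,\nu)$ in a dense $G_\delta$-subset of $\D^\alpha$, there are infinitely many such solutions, no two of which differ by a reparametrization. More precisely, for every open ball $U$ with $\overline U\cap\gamma(\partial\Sigma)=\emptyset$, the numbers $\W(f;U)$ are finite and unbounded as $f$ ranges over the solutions. In particular, the union of the solutions is dense in $\R^3$.
\end{enumerate}
\end{thm}

The examples above show that, in general, neither (a) nor the smooth version of (b) extends to all data. To our knowledge, Theorem~\ref{thm:main} is the first existence result for unbranched solutions of prescribed topology that needs no smallness, symmetry or energy assumption.

Our second result concerns the $C^\infty$-topology. It involves the \emph{boundary potential}
\begin{equation}\label{eq:B}
B_D(p):=\int_{\partial\Sigma}\frac{\langle\gamma-p,\nu\rangle}{|\gamma-p|^2}\,ds,\qquad p\in\R^3\setminus\gamma(\partial\Sigma),
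\end{equation}
where $ds$ is the arclength element of $\gamma$. This is the boundary term in Simon's monotonicity formula \cite{Si}, and its supremum enters the thresholds in \cite{BS}. Here its critical points are what matters.

\begin{thm}\label{thm:smooth}
Let $\U\subset\D^\infty$ be the set of data $D$ for which $B_D$ has a nondegenerate critical point. Then $\U$ is open in $\D^\infty$, and it is dense in $\D^\alpha$ for every $\alpha\in(0,\frac12)$. Statements (a) and (b) of Theorem~\ref{thm:main} hold with $\D^\alpha$ replaced by $\U$, equipped with the $C^\infty$-topology, and with all solutions in $C^\infty(\Sigma)$.
\end{thm}

The proofs rest on four tools.
\begin{itemize}
\item[\cb1] \emph{Balancing.} A point $p$ is critical for $B_D$ exactly when the datum obtained by inversion at $p$ has zero total flux. A slight tilt of $\nu$ on a short arc creates such a point (Lemma~\ref{lem:balance}).
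\item[\cb2] \emph{Minimal surfaces with planar ends.} A datum with zero flux is close to one carried by minimal strips. We approximate these strips by a complete minimal surface with embedded planar ends. As Bryant \cite{Br1} observed, inverting back gives a compact Willmore immersion. Runge theorems for minimal surfaces of finite total curvature are due to L\'opez \cite{Lo} and Alarc\'on and L\'opez \cite{AL}, and we use their method of controlling periods; see also \cite{AFL}. These theorems do not provide embedded planar ends, so we prove the version we need. The ends are split by a transformation of Moutard type. Compare Taimanov \cite{Ta} and Bryant's use of the complex conformal group in \cite{Br2}.
\item[\cb3] \emph{Nondegeneracy.} Moving the boundary slightly inwards removes the kernel of the linearized problem. The argument is that of Smale's Morse index theorem \cite{Sm}.
\item[\cb4] \emph{Weighted spaces.} A nondegenerate solution persists under $C^{1+\alpha}$-perturbations of the data. The idea of reaching this class by distance weights is taken from \cite{Gu}.
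\end{itemize}
The passage from these facts to generic density follows the Baire category scheme of Irie, Marques and Neves \cite{IMN}.

The solutions constructed here have large energy and self-intersections. We obtain no information on minimizers or on graphical solutions. The restriction $\alpha<\frac12$ is used only in \cb1. We do not know whether the solvable data are dense in all of $\D^\infty$ for the $C^\infty$-topology.

The paper is organized as follows. Section~\ref{sec:bal} carries out the balancing. Section~\ref{sec:pre} contains the weighted linear theory and the facts on spinors that we need. In Section~\ref{sec:ex} we construct solutions near balanced data, prove their stability, and deduce Theorems~\ref{thm:smooth} and~\ref{thm:main}.

\section{Balancing the Boundary Data}\label{sec:bal}

The \emph{flux} of a datum is the vector $\int_{\partial\Sigma}\nu\,ds$. The inversion $\iota_p(x):=(x-p)/|x-p|^2$ has differential $|x-p|^{-2}R(x-p)$, where $R(x)$ is the reflection in the plane $x^\perp$. It maps $D=(\gamma,\nu)$ to the datum $(\iota_p\circ\gamma,R(\gamma-p)\nu)$, whose flux is
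\begin{equation}\label{eq:flux}
\int_{\partial\Sigma}\frac{R(\gamma-p)\nu}{|\gamma-p|^2}\,ds=-\nabla B_D(p).
\end{equation}
We call $D$ \emph{balanced} if $B_D$ has a critical point in $\R^3\setminus\gamma(\partial\Sigma)$.

\begin{lemma}\label{lem:balance}
Let $\alpha\in(0,\frac12)$, and let $(\gamma,\nu)$ be a smooth clamped datum with $\gamma$ injective. Then there are smooth clamped data $(\gamma,\nu_\lambda)$, with $\nu_\lambda\to\nu$ in $C^\alpha$ as $\lambda\to0$, whose boundary potentials have a nondegenerate critical point.
\end{lemma}

\begin{proof}
\step1{A model function}
For a bounded function $\psi$ on $\R$, let
\[
P[\psi](t,r):=\frac1\pi\int_\R\frac{r\,\psi(\sigma)}{r^2+(t-\sigma)^2}\,d\sigma,\qquad r>0,
\]
be its Poisson integral. For $\xi\in\R$ put
\[
m_\psi(t,r,\xi):=P[(\xi-\psi)^2]=(\xi-P[\psi])^2+P[\psi^2]-P[\psi]^2 .
\]
Let $z=t+ir$ and $\zeta=(i-z)/(i+z)$. On the real line, $\psi_0(\sigma):=(1+\sigma^2)^{-1}$ equals $\frac12(1+\re\zeta)$. Therefore
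\[
m_{\psi_0}=\Big(\xi-\frac12-\frac12\re\zeta\Big)^2+\frac18\big(1-|\zeta|^2\big).
\]
This function has a nondegenerate critical point at $(0,1,\frac12)$. We fix $\psi\in C_c^\infty(\R)$ so close to $\psi_0$ in the supremum norm that $m_\psi$ also has a nondegenerate critical point.

\step2{Tilting the conormal}
Parametrize an arc of $\gamma$ by arclength $s$, and let $n=\gamma'\times\nu$. After a rigid motion, $\gamma(0)=0$ and $(\gamma',\nu,n)(0)=(e_1,e_2,e_3)$. Fix $\beta\in(\alpha,\frac12)$ and set
\[
\varepsilon:=\lambda^\beta,\qquad\theta(s):=\varepsilon\psi(s/\lambda),\qquad\nu_\lambda:=\cos\theta\,\nu+\sin\theta\,n .
\]
Then $\|\nu_\lambda-\nu\|_{C^\alpha}\le C\lambda^{\beta-\alpha}\to0$.

Let $B$ be the potential of $(\gamma,\nu_\lambda)$. Let $B^0$ be the potential of the line $s\mapsto se_1$ with conormal $\nu^0=\cos\theta\,e_2+\sin\theta\,e_3$. At the point $p=\lambda(t,r\cos\varepsilon\xi,r\sin\varepsilon\xi)$ we have
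\begin{equation}\label{eq:model}
B^0(p)=-\pi P\big[\cos(\varepsilon(\xi-\psi))\big](t,r)=-\pi+\frac\pi2\varepsilon^2m_\psi(t,r,\xi)+O(\varepsilon^4).
\end{equation}
The error is estimated in $C^2$ on compact subsets of $\{r>0\}$.

\step3{Comparison}
Let $p=\lambda q$, where $q$ lies in a compact set disjoint from $\R e_1$. For $|s|\le c$ we have $|\gamma(s)-se_1|\le Cs^2$ and $|\nu_\lambda-\nu^0|\le C|s|$. If $c$ is small, the segment from $\gamma(s)$ to $se_1$ has distance at least $c'(|s|+\lambda)$ from $p$. Since $\gamma$ is injective, the rest of $\gamma$ stays away from $p$. The kernel in \eqref{eq:B} is homogeneous of degree $-1$ in $\gamma-p$. Hence, for $k=1,2$,
\[
\big|\nabla_q^k\big[(B-B^0)(\lambda q)\big]\big|\le C\lambda^k\Big(1+\int_{-c}^c\frac{|s|\,ds}{(|s|+\lambda)^{k+1}}\Big)\le C\lambda|\log\lambda|=o(\varepsilon^2).
\]
The last step uses $\beta<\frac12$. Together with \eqref{eq:model}, this shows that the first and second derivatives of $\varepsilon^{-2}B$ in the variables $(t,r,\xi)$ converge locally uniformly to those of $\frac\pi2m_\psi$. These variables are local coordinates on $\R^3$. Thus $B$ has a nondegenerate critical point for all small $\lambda$.
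\end{proof}

\section{Preliminaries}\label{sec:pre}

\subsection{Weighted H\"older Spaces}\label{ss:spaces}

Fix $\alpha\in(0,1)$ and a smooth metric $g$ on $\Sigma$. Let $d$ be the distance to $\partial\Sigma$, and let $B_x$ be the ball of radius $d(x)/2$ about $x$. For $k\in\N_0$ and $\delta\in\R$, we denote by $\Lambda^k_\delta$ the Banach space of functions on $\mathring\Sigma$ with finite norm
\[
\|w\|_{\Lambda^k_\delta}:=\sup_{x\in\mathring\Sigma}\ d(x)^{-\delta}\|w\|_{C^{k+\alpha}(B_x)} .
\]
Here the H\"older norm on $B_x$ is computed in the rescaled metric $d(x)^{-2}g$. These spaces do not depend on $g$, and they decrease as $\delta$ increases. Differentiation lowers both $k$ and $\delta$ by one. Moreover,
\[
C^\alpha(\Sigma)\subset\Lambda^0_0,\qquad\Lambda^0_\delta\cdot\Lambda^0_{\delta'}\subset\Lambda^0_{\delta+\delta'},\qquad\Lambda^4_{1+\alpha}\subset C^{1+\alpha}(\Sigma).
\]
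Elements of $\Lambda^4_{1+\alpha}$ vanish on $\partial\Sigma$ together with their gradient.

\begin{lemma}\label{lem:ext}
Let $f$ be a smooth immersion with trace $(\gamma_0,\nu_0)$. There is a linear map $(V_0,V_1)\mapsto V$, defined on pairs of $\R^3$-valued functions on $\partial\Sigma$, such that
\[
\|V\|_{C^{1+\alpha}(\Sigma)}+\|\nabla^2V\|_{\Lambda^2_{\alpha-1}}\le C\big(\|V_0\|_{C^{1+\alpha}}+\|V_1\|_{C^\alpha}\big).
\]
The function $V$ is smooth in $\mathring\Sigma$, and it is smooth on $\Sigma$ if $V_0$ and $V_1$ are smooth. If $(\gamma,\nu)$ is a clamped datum close to $(\gamma_0,\nu_0)$ in $C^{1+\alpha}\times C^\alpha$ and $(V_0,V_1)=(\gamma-\gamma_0,\nu-\nu_0)$, then $f+V$ is an immersion with trace $(\gamma,\nu)$.
\end{lemma}

\begin{proof}
Let $(t,y)$ be boundary normal coordinates for the metric induced by $f$, so that $\partial_yf=-\nu_0$ at $y=0$. Take an even mollifier $\rho$ and a cut-off function $\chi$ equal to one near $y=0$, and put
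\[
V(t,y):=\chi(y)\int_\R\rho(u)\big(V_0(t-yu)-yV_1(t-yu)\big)\,du .
\]
Near $y=0$, the first derivatives of $V$ are sums of convolutions of $V_0'$ and $V_1$ with test functions rescaled to width $y$. Hence they belong to $C^\alpha$, and their derivatives of order $k\geq1$ are $O(y^{\alpha-k})$. This gives the estimate. At $y=0$ we have $V=V_0$ and $\partial_yV=-V_1$. In the last assertion, therefore, $f+V=\gamma$ and $\partial_y(f+V)=-\nu$ on $\partial\Sigma$, and $\nu$ is a unit vector orthogonal to $\gamma'$.
\end{proof}

In particular, a smooth clamped datum that is close in $C^{1+\alpha}\times C^\alpha$ to a given element of $\D^\infty$ belongs to $\D^\infty$. The clamped data form a locally closed subset of $C^{1+\alpha}\times C^\alpha$, and the smooth ones form a locally closed subset of $C^\infty\times C^\infty$. It follows that $\D^\alpha$ and $\D^\infty$ are completely metrizable, and hence Baire spaces.

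\subsection{Weighted Estimates and Existence Results}

\begin{prop}\label{prop:lin}
Let $L$ be a formally self-adjoint operator on $(\Sigma,g)$ with smooth coefficients and the same principal part as $\Delta_g^2$. Assume that $Lw=0$ has no nonzero solution in $W^{2,2}_0(\Sigma)$. Then $L\colon\Lambda^4_\delta\to\Lambda^0_{\delta-4}$ is an isomorphism for every $\delta\in(1,2)$.
\end{prop}

\begin{proof}
By the Fredholm alternative and Schauder theory \cite{ADN,GGS}, for $h\in C^\alpha(\Sigma)$ there is a unique $\phi\in C^{4+\alpha}(\Sigma)$ with $L\phi=h$ and $\phi=|\nabla\phi|=0$ on $\partial\Sigma$. It is smooth if $h$ is smooth. Let $\chi_\varepsilon=\chi(d/\varepsilon)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals one on $[2,\infty)$.

\step1{Injectivity}
Suppose that $Lw=0$ and $|w|\le Cd^\delta$. Let $h\in C_c^\infty(\mathring\Sigma)$, with $\phi$ as above. The commutator $[L,\chi_\varepsilon]\phi$ is $O(\varepsilon^{-2})$ and is supported in $\{\varepsilon\le d\le2\varepsilon\}$. Hence
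\[
0=\int wL(\chi_\varepsilon\phi)=\int w\chi_\varepsilon h+O(\varepsilon^{\delta-1}).
\]
Letting $\varepsilon\to0$ gives $\int wh=0$. Thus $w=0$.

\step2{The half-plane}
Suppose that $w$ is biharmonic in $\{x_2>0\}$ and $|w|\le x_2^\delta$. For a fixed point $\xi$ with mirror image $\bar\xi$, the Green function of the clamped problem is
\[
G(x)=\frac1{16\pi}\Big(4x_2\xi_2-|x-\xi|^2\log\frac{|x-\bar\xi|^2}{|x-\xi|^2}\Big).
\]
It satisfies $|\nabla^kG|\le C_k|x|^{-k}$ for large $|x|$. Let $\eta_R(x)=1-\chi(|x|/R)$. The cut-off argument of \cb1 allows us to test the equation with $\eta_RG$. We obtain $w(\xi)=-\int w\,[\Delta^2,\eta_R]G=O(R^{\delta-2})$. Thus $w=0$.

\step3{A priori estimate}
We claim that $\|w\|_{\Lambda^4_\delta}\le C\|Lw\|_{\Lambda^0_{\delta-4}}$ for $w\in\Lambda^4_\delta$. By the interior Schauder estimates it suffices to bound $\sup d^{-\delta}|w|$. If this fails, there are $w_k\in\Lambda^4_\delta$ and points $x_k$ with
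\[
|w_k|\le d^\delta,\qquad|w_k(x_k)|\ge\tfrac12d(x_k)^\delta,\qquad Lw_k\to0\ \text{ in }\Lambda^0_{\delta-4}.
\]
If $x_k$ has an interior accumulation point, a subsequence of $w_k$ converges locally to a function contradicting \cb1. Otherwise, dilate boundary normal coordinates centred at the foot point of $x_k$ by $d(x_k)^{-1}$, and divide $w_k$ by $d(x_k)^\delta$. A subsequence then converges locally to a function contradicting \cb2.

\step4{Surjectivity}
For $h\in\Lambda^0_{\delta-4}$, the functions $\chi_\varepsilon h\in C^\alpha(\Sigma)$ are bounded in $\Lambda^0_{\delta-4}$. The corresponding classical solutions lie in $\Lambda^4_\delta$ because $\delta<2$, and they are bounded there by \cb3. A locally convergent subsequence yields $w\in\Lambda^4_\delta$ with $Lw=h$.
\end{proof}

\subsection{Spinors and Minimal Surfaces}\label{ss:spin}

We recall some classical facts; see \cite{KS,Pi}. An immersion of an oriented surface into $\R^3$ induces a spin structure. It is determined by the parity of the number of twists in the images of thin bands around simple closed curves. These parities are unchanged by $C^1$-small perturbations and by inversions centred off the band. Two immersions are regularly homotopic if and only if they induce the same spin structure. The spin structures form an affine space over $H^1(\,\cdot\,;\Z_2)$. In particular, a spin structure is determined by its restriction to the complement of a finite set.

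On a Riemann surface $M$, a spin structure is a holomorphic line bundle $S$ with an identification of $S\otimes S$ with the canonical bundle. Products of two sections of $S$ are thus $1$-forms. For a pair $s=(s_1,s_2)^T$ of sections, put
\[
\Phi(s):=\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big).
\]
The components of $\Phi(s)$ and the entries of the symmetric matrix $ss^T$ determine each other linearly. The conformal minimal immersions inducing $S$ are the maps $X=\re\int\Phi(s)$, where $s$ is a holomorphic pair without zeros and $\Phi(s)$ has purely imaginary periods. A zero of $s$ always means a common zero of $s_1$ and $s_2$. The flux of $X$ along a cycle, that is, the integral of the conormal, is the imaginary part of the period. The immersion is planar if and only if $s_1$ and $s_2$ are linearly dependent.

Suppose that $s$ has a simple pole at $z=0$ and that $ss^T$ has no residue there. Then $X=\re(c/z+h(z))$, where $h$ is holomorphic, $c\in\C^3\setminus\{0\}$ and $c\cdot c=0$. This is an \emph{embedded planar end}. For $\iota:=\iota_0$ we find
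\begin{equation}\label{eq:end}
\iota\circ X=\frac{\re(c\bar z)+|z|^2\re h}{\frac12|c|^2+2\langle\re(c\bar z),\re h\rangle+|z|^2|\re h|^2}.
\end{equation}
Hence $\iota\circ X$ extends across $z=0$ as a real-analytic immersion, and it satisfies \eqref{eq:E} there by continuity \cite{Br1}.

\subsection{Approximation with Prescribed Periods}

We use the following form of the Runge--Mergelyan theorem.

\medskip
\noindent\textbf{(RM)} \emph{Let $M$ be a closed Riemann surface and $\mathcal L$ a holomorphic line bundle on $M$. Let $E\subsetneq M$ be compact, and let $Q\subset M\setminus E$ be a finite set meeting every component of $M\setminus E$. Then every continuous section of $\mathcal L$ over $E$ that is holomorphic in the interior of $E$ is a uniform limit of meromorphic sections on $M$ with poles in $Q$.}
\medskip

For functions this is due to Bishop \cite{Bi} and Royden \cite{Ro}. For the general case, the Riemann--Roch theorem gives meromorphic sections $\tau_j$ with poles in $Q$ and no common zero in $M\setminus Q$. On this open Riemann surface there are holomorphic sections $\lambda_j$ of $\mathcal L^{-1}$ with $\sum\lambda_j\tau_j=1$. One then writes $h=\sum(\lambda_jh)\tau_j$ and approximates the functions $\lambda_jh$.

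\begin{lemma}\label{lem:per}
Let $\mathcal A_0$ be a dense linear subspace of a complex Fr\'echet space $\mathcal A$, and let $\mathcal P\colon\mathcal A\to\C^n$ be a continuous polynomial map. If the differential of $\mathcal P$ at $s$ is surjective, then $s$ is a limit of elements $s'\in\mathcal A_0$ with $\mathcal P(s')=\mathcal P(s)$.
\end{lemma}

\begin{proof}
By density there is an $n$-dimensional subspace $F\subset\mathcal A_0$ on which the differential is bijective. Choose $s_k\in\mathcal A_0$ with $s_k\to s$. The maps $h\mapsto\mathcal P(s_k+h)$ on $F$ converge in $C^1_{\rm loc}$ to $h\mapsto\mathcal P(s+h)$. The inverse function theorem gives $h_k\to0$ in $F$ with $\mathcal P(s_k+h_k)=\mathcal P(s)$.
\end{proof}

We also record an elementary observation.

\medskip
\noindent\textbf{(N)} \emph{Given finitely many continuous sections $s_j$ of $S$ along an arc, there is a smooth section $h\not\equiv0$, supported in the interior of the arc, with $\int h^2=0$ and $\int hs_j=0$ for all $j$.}
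\medskip

Indeed, the linear conditions leave a space of dimension at least two. On such a space every complex quadratic form has a nontrivial zero.

\section{Existence and Regularity Results for the Willmore Equation}\label{sec:ex}

\subsection{Preliminary Results}

In Lemma~\ref{lem:moutard} and Proposition~\ref{prop:runge}, $M$ is a closed Riemann surface with a spin structure $S$. The first result lowers the order of the poles of a pair and removes its zeros, without changing any period.

\begin{lemma}\label{lem:moutard}
Let $s$ be a meromorphic pair on $M$ with linearly independent components. Assume that $ss^T$ has no residues and that all poles of $s$ have order at most $m$, where $m\ge1$. Let $K\subsetneq M$ be a compact set containing no pole. Then there are a meromorphic pair $\tilde s$ and a meromorphic matrix-valued function $T$ such that
\[
\tilde s\tilde s^T=ss^T-dT,
\]
the quantities $\tilde s-s$ and $T$ are arbitrarily small on $K$, and the following holds.
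\begin{enumerate}
\item[(a)] If $m\ge2$, all poles of $\tilde s$ have order at most $m-1$.
\item[(b)] If $m=1$, then $\tilde s$ has only simple poles and no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the finite set of poles and zeros of $s$. We may assume $Z\ne\emptyset$. Fix $q_*\in M\setminus(K\cup Z)$. At each pole $q$ choose a component $s_{i(q)}$ whose pole has the largest order.

\step1{An auxiliary section}
We construct a meromorphic section $\sigma$ of $S$, with poles only at $q_*$ and at the poles of $s$, such that
\begin{enumerate}
\item[(i)] $\sigma-s_{i(q)}$ vanishes to order at least $m$ at each pole $q$ of $s$;
\item[(ii)] $\sigma\ne0$ at the zeros of $s$;
\item[(iii)] the forms $\sigma^2$, $\sigma s_1$ and $\sigma s_2$ are exact.
\end{enumerate}
Since a pole of any order is allowed at $q_*$, the Riemann--Roch theorem gives a section $\sigma_*$ satisfying (i) and (ii). The same two properties hold for $\sigma=\sigma_*+h$ whenever $h$ is a section of $S(-mZ)$ with its only pole at $q_*$. By (i), the forms in (iii) have no residues at the poles of $s$. By the residue theorem they have none at $q_*$ either. This finishes the construction if $M$ is a sphere.

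Otherwise, let $G\subset M\setminus(Z\cup\{q_*\})$ be a bouquet of loops $c_j$ that form a basis of $H_1(M)$, with $M\setminus G$ a disc. By (N) there is a continuous section $\sigma^0$ on $G$ which, on each loop, is nonzero, is supported in a proper subarc away from the base point, and satisfies
\[
\int_{c_j}(\sigma^0)^2=\int_{c_j}\sigma^0s_1=\int_{c_j}\sigma^0s_2=0 .
\]
Since $s_1,s_2$ are linearly independent on every arc, the sections $\sigma^0,s_1,s_2$ are linearly independent on each loop. Hence the map sending a continuous section on $G$ to all these integrals has surjective differential at $\sigma^0$. Apply (RM) and Lemma~\ref{lem:per} to the section $\sigma^0-\sigma_*$ of $S(-mZ)$ over $G$. This gives $h$ for which all the periods vanish, and (iii) follows.

\step2{The transformation}
Choose meromorphic $\omega$ and $\eta=(\eta_1,\eta_2)^T$ with $d\omega=\sigma^2$ and $d\eta=\sigma s$. Let $c\in\C$ be large and such that $-c$ is a regular value of $\omega$. For $b\in\C^2$ with $|b|\le1$, put
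\begin{equation}\label{eq:moutard}
\tau:=\frac{\sigma}{\omega+c},\qquad\tilde s:=s-\tau(\eta+b),\qquad T:=\frac{(\eta+b)(\eta+b)^T}{\omega+c}.
\end{equation}
Differentiating $T$ gives $\tilde s\tilde s^T=ss^T-dT$. Since $\sigma,\omega,\eta$ have no poles on $K$, both $\tilde s-s$ and $T$ tend to zero on $K$ as $c\to\infty$.

\step3{Poles}
The zeros of $\omega+c$ are simple, and $\tilde s$ has at most simple poles there.

Let $q$ be a pole of $s$ of order $k$. By (i), $\sigma$ has a pole of order exactly $k$ at $q$. Hence $\omega$ has a pole of order $2k-1$, and $\tau$ vanishes to order exactly $k-1$. Near $q$ write $s=\sigma v+r$, where $v\in\C^2$ is constant and $r$ has a pole of order at most $k-1$. The meromorphic function $\varrho:=\eta-(\omega+c)v$ satisfies $d\varrho=\sigma r$, so its pole has order at most $2k-2$. Therefore
\[
\tilde s=r-\tau(\varrho+b)
\]
has a pole of order at most $k-1$ at $q$.

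Finally, suppose that $\sigma$ has a pole of order $k$ at $q_*$. Then $k\ge2$, because $s(q_*)\ne0$ and $\sigma s$ has no residue. Comparing leading terms in \eqref{eq:moutard}, we see that $\tilde s$ is regular at $q_*$, with
\begin{equation}\label{eq:qstar}
\tilde s(q_*)=\Big(1-\frac{2k-1}{k-1}\Big)s(q_*)=-\frac k{k-1}\,s(q_*)\ne0 .
\end{equation}
This proves the assertions on poles in (a) and (b).

\step4{Zeros}
Let $m=1$. The finite values of the meromorphic map $s/\tau-\eta$ form a null set in $\C^2$. Choose $b$ outside this set. Then $\tilde s=\tau\,(s/\tau-\eta-b)$ can vanish only where $\tau$ does. A zero of $\tau$ is either a multiple pole of $\sigma$ or a zero of $\sigma$. In the first case it is $q_*$, and \eqref{eq:qstar} applies. In the second case $\omega+c\ne0$ there, because $-c$ is a regular value, and $\tilde s=s\ne0$ by (ii).
\end{proof}

\begin{prop}\label{prop:runge}
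Let $K\subsetneq M$ be a nonempty compact subsurface with smooth boundary, not necessarily connected. Let $X$ be a conformal minimal immersion of a neighbourhood of $K$ that induces $S$ there and is non-planar on each component of $K$. Assume that the flux of $X$ along the boundary of each component of $M\setminus K$ vanishes.

Then $X$ is a uniform limit on $K$ of conformal minimal immersions $\tilde X\colon M\setminus P\to\R^3$ that induce $S$, where $P\subset M\setminus K$ is a finite set depending on $\tilde X$ and every point of $P$ is an embedded planar end.
\end{prop}

\begin{proof}
Write $dX=\re\Phi(s)$.

\step1{Extension to arcs}
Let $U_i$ be the components of $M\setminus K$. Attach finitely many disjoint smooth arcs to $K$ so that, for the resulting connected set $E$, each $U_i\setminus E$ is an open disc. Choose a point $q_i$ in each of these discs, and let $Q=\{q_i\}$. Then $M\setminus Q$ deformation retracts onto $E$.

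Let $I$ be one of the arcs, running from $x$ to $y$. Extend $s$ continuously to $I$ so that it vanishes on a subarc. On this subarc add $\sum_{j=1}^3h_jv_j$, where the $h_j\not\equiv0$ have disjoint supports and $v_j\in\C^2$ are such that the vectors $\Phi(v_j)$ form a basis of $\C^3$. By scaling, or by (N), the numbers $\int h_j^2$ can be prescribed freely. We can thus arrange that
\[
\re\int_I\Phi(s)=X(y)-X(x),
\]
and the components of $s$ are linearly independent on $I$. Now $\re\Phi(s)$ has a primitive on $E$ that extends $X$.

\step2{Meromorphic approximation}
The set $E$ deformation retracts onto a finite graph $G$, each of whose edges is an attached arc or lies in $K$. Every component of $M\setminus G$ meets $Q$. The components of $s$ are linearly independent on every edge; in $K$ this holds because $X$ is non-planar and $s$ is holomorphic. Using a spanning tree, choose a basis $c_j$ of $H_1(G)$ such that each $c_j$ contains an edge lying in no other $c_l$.

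Consider $\mathcal P(s):=(\int_{c_j}ss^T)_j$ on the space of continuous pairs on $E$ that are holomorphic in the interior. Its differential at $s$ is surjective. Otherwise there would be symmetric matrices $A_j$, not all zero, with $\sum_j\int_{c_j}h^TA_js=0$ for all such pairs $h$. By (RM), applied to $G$, this would hold for all continuous pairs $h$ on $G$. Then $A_js=0$ on an edge, which forces $A_j=0$ for every $j$.

By (RM) and Lemma~\ref{lem:per} there is a meromorphic pair $s'$ with poles in $Q$ that is close to $s$ on $E$ and has the same periods. In particular, the periods of $\Phi(s')$ on $M\setminus Q$ are purely imaginary. A small loop around $q_i$ is homologous to $\partial U_i$, where the flux vanishes. Hence $\Phi(s')$ has no residues. Since $E$ is connected, a primitive of $\re\Phi(s')$ is close to $X$ on $K$.

\step3{Splitting the ends}
Starting from $s'$, apply Lemma~\ref{lem:moutard}(a) finitely many times and then Lemma~\ref{lem:moutard}(b) once. The components remain linearly independent, since they change little on $K$. Each step changes $\Phi$ by the differential of a meromorphic function that is small on $K$. The final pair $\tilde s$ has only simple poles and no zeros, and $\Phi(\tilde s)$ has no residues and purely imaginary periods. Thus $\tilde X=\re\int\Phi(\tilde s)$ has the required properties.
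\end{proof}

The next lemma is an approximate solution of Bj\"orling's problem. We identify a two-sided collar of each component of $\partial\Sigma$ with a neighbourhood of $\{y=0\}$ in the cylinder $\{z=t+iy : t\in\R/2\pi\Z\}$, so that $\Sigma$ corresponds to $y\ge0$.

\begin{lemma}\label{lem:bj}
Every smooth clamped datum with zero flux is a $C^\infty$-limit of data with zero flux of the form
\[
\big(X,\,-\partial_yX/|\partial_yX|\big)\big|_{y=0},
\]
where $X$ is a conformal minimal immersion of thin collars and is non-planar on each of them.
\end{lemma}

\begin{proof}
We work on one component. The vector $\gamma'+i|\gamma'|\nu\in\C^3$ is nonzero and isotropic. Hence it equals $\Phi(s)$ for a smooth function $s\colon\R\to\C^2\setminus\{0\}$ that is $2\pi$-periodic or antiperiodic. Moreover, $\int_0^{2\pi}\Phi(s)\,dt$ is $i$ times the flux of this component.

If the components of $s$ are linearly dependent, then $s$ takes values in a line $\C v$. In that case replace $s$ by $s+\varepsilon hv'$, where $v'\notin\C v$ and $h$ is given by (N). This makes the components independent and leaves $\int ss^T$ unchanged.

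Now the map $s\mapsto\int_0^{2\pi}ss^T\,dt$ has surjective differential at $s$. By Lemma~\ref{lem:per}, $s$ is a $C^\infty$-limit of finite Fourier sums $s'$ with the same integral. These extend to entire functions. The map $X=\gamma(0)+\re\int_0^z\Phi(s')\,dz$ is single-valued on the cylinder and is an immersion near $y=0$. It has the same flux as the given component, and its datum is close to $(\gamma,\nu)$.
\end{proof}

\subsection{Solutions near Balanced Data}

For a smooth Willmore immersion $f$, let
\[
L_fw:=\frac{d}{dt}\Big|_{t=0}\E(f+twN).
\]
This operator has the principal part of $\Delta_f^2$. It is formally self-adjoint, because $\frac12\int vL_fw\,dA$ is the second variation of $\W$ at $f$. We call $f$ \emph{nondegenerate} if $L_fw=0$ has no nonzero solution in $W^{2,2}_0(\Sigma)$.

\begin{prop}\label{prop:dense}
Let $D\in\D^\infty$ be balanced, let $U\subset\R^3$ be an open ball, and let $n\in\N$. Then $D$ is a $C^\infty$-limit of traces of smooth nondegenerate Willmore immersions $f\in\Hc$ with $\W(f;U)>n$.
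\end{prop}

\begin{proof}
\step1{Minimal strips}
After a translation, $\nabla B_D(0)=0$. By \eqref{eq:flux}, the image of $D$ under the involution $\iota=\iota_0$ has zero flux. Let $X$ be given by Lemma~\ref{lem:bj} for this image. We take the collars so thin that $X$ omits the origin. The datum of $\iota\circ X$ is then as close to $D$ as we wish.

Let $M$ be the double of $\Sigma$, with a complex structure for which the collar coordinates are holomorphic. Since $M$ retracts onto $\Sigma$, the restriction $H^1(M;\Z_2)\to H^1(\Sigma;\Z_2)$ is surjective. Hence the spin structure of the class $\Hc$ extends to a spin structure $S$ on $M$. Along $\partial\Sigma$, the bands described by $\iota\circ X$ are close to those of an immersion in $\Hc$. Therefore $X$ induces $S$ on the collars.

\step2{Additional discs}
Let $X_*$ be a non-planar conformal minimal immersion of a neighbourhood of the closed unit disc, with image in $\iota(U\setminus\{0\})$ and with $\langle X_*,N_{X_*}\rangle\ne0$ at the centre. A small, suitably placed piece of Enneper's surface will do. The mean curvature of $\iota\circ X_*$ is $\pm4\langle X_*,N_{X_*}\rangle$. Hence $\iota\circ X_*$ has Willmore energy $e>0$ on the disc of radius $\frac12$.

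Choose $l>n/e$ disjoint closed coordinate discs in $\mathring\Sigma$, disjoint from the collars, and set $X:=X_*$ on each of them. Let $K$ be the union of these discs and of closed two-sided collars. The set $M\setminus K$ has two components, one in each half of $M$. The flux along the boundary of either component vanishes, since the total flux along $\partial\Sigma$ vanishes and the discs contribute nothing.

\step3{A closed Willmore surface}
Proposition~\ref{prop:runge} gives $\tilde X\colon M\setminus P\to\R^3$ close to $X$ on $K$. Both maps are harmonic, so they are also close in $C^\infty$ on compact subsets of the interior of $K$. After an arbitrarily small translation, $\tilde X$ omits the origin. By \eqref{eq:end}, $F:=\iota\circ\tilde X$ extends to a real-analytic Willmore immersion $M\to\R^3$. It induces $S$ on $M\setminus P$, and hence on $M$. Thus $F|_\Sigma\in\Hc$, the trace of $F|_\Sigma$ is as close to $D$ as we wish, and $\W(F|_\Sigma;U)>n$.

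\step4{Nondegeneracy}
For small $t\geq 0$ let $\Sigma_t:=\Sigma\setminus\{0\le y<t\}$. We claim that $F|_{\Sigma_t}$ is degenerate for only finitely many $t$.

Let $t_1<\dots<t_k$ be degenerate values, with nonzero kernel elements $w_j\in W^{2,2}_0(\Sigma_{t_j})$ extended by zero to $M$. Let $\mathcal Q$ be the symmetric bilinear form of $L_F$ on $W^{2,2}(M)$. For $i\le j$, the function $w_j$ is an admissible test function in the equation for $w_i$. Hence $\mathcal Q(w_i,w_j)=0$, and $\mathcal Q$ vanishes on the span of the $w_j$.

The coefficients of $L_F$ are real-analytic. So $w_i$ is real-analytic in the connected set $\mathring\Sigma_{t_i}$ and does not vanish identically on $\Sigma_{t_i}\setminus\Sigma_{t_{i+1}}$. It follows that the $w_j$ are linearly independent. Therefore $k$ is at most the number of nonpositive eigenvalues of $L_F$ on the closed surface $M$, counted with multiplicity. This number is finite, which proves the claim.

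Finally, choose diffeomorphisms $\Psi_t\colon\Sigma\to\Sigma_t$ that converge smoothly to the identity as $t\to0$. For all sufficiently small $t>0$, the immersion $f=F\circ\Psi_t$ has the required properties.
\end{proof}

\subsection{Stability and Boundary Regularity}

\begin{prop}\label{prop:stable}
Let $\alpha\in(0,1)$, and let $f$ be a smooth nondegenerate Willmore immersion of $\Sigma$. Then every clamped datum $D$ sufficiently close to $\Tr f$ in $C^{1+\alpha}\times C^\alpha$ is the trace of a Willmore immersion $f_D\in C^{1+\alpha}(\Sigma)\cap C^\infty(\mathring\Sigma)$. As $D\to\Tr f$, we have $f_D\to f$ in $C^{1+\alpha}(\Sigma)$ and in $C^4_{\rm loc}(\mathring\Sigma)$. If $D$ is smooth, then $f_D\in C^\infty(\Sigma)$.
\end{prop}

\begin{proof}
\step1{Existence}
In local coordinates, for any immersion $\tilde f$ with metric $\tilde g$ and normal $\tilde N$,
\begin{equation}\label{eq:struct}
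\E(\tilde f)=\tilde g^{ij}\tilde g^{kl}\langle\partial_{ijkl}\tilde f,\tilde N\rangle+b(\partial\tilde f)\star\partial^3\tilde f\star\partial^2\tilde f+c(\partial\tilde f)\star\partial^2\tilde f\star\partial^2\tilde f\star\partial^2\tilde f .
\end{equation}
Here $\star$ denotes a contraction, and $b,c$ are smooth functions on the matrices of rank two.

We put $\tilde f=f+V+wN$, where $V$ is the extension of $(V_0,V_1)$ from Lemma~\ref{lem:ext} and $w\in\Lambda^4_{1+\alpha}$. Then $\partial\tilde f\in C^\alpha$ and $\partial^k\tilde f\in\Lambda^0_{1+\alpha-k}$ for $k=2,3,4$. The three terms in \eqref{eq:struct} belong to $\Lambda^0_{\alpha-3}$, $\Lambda^0_{2\alpha-3}$ and $\Lambda^0_{3\alpha-3}$, respectively. They are bounded multilinear expressions in the higher derivatives, with coefficients that depend smoothly on $\partial\tilde f\in C^\alpha$. Hence
\[
(V_0,V_1,w)\longmapsto\E(f+V+wN)\in\Lambda^0_{\alpha-3}
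\]
is a $C^1$-map near the origin of $C^{1+\alpha}\times C^\alpha\times\Lambda^4_{1+\alpha}$. It vanishes at the origin. Its derivative there with respect to $w$ is $L_f$, which is an isomorphism by Proposition~\ref{prop:lin}.

The implicit function theorem gives a solution $w$ that depends continuously on $(V_0,V_1)=D-\Tr f$. Put $f_D:=f+V+wN$. Since $w$ vanishes to first order on $\partial\Sigma$, we have $\Tr f_D=D$.

Because $\langle N,\tilde N\rangle>0$, equation \eqref{eq:struct} takes the elliptic form
\begin{equation}\label{eq:w}
a^{ijkl}(x,w,\partial w)\,\partial_{ijkl}w=\mathcal R,\qquad a^{ijkl}=\tilde g^{ij}\tilde g^{kl}.
\end{equation}
Here $\mathcal R$ is a sum of terms of the types $1$, $\partial^2w$, $(\partial^2w)^2$, $(\partial^2w)^3$, $\partial^3w$ and $\partial^3w\,\partial^2w$, with coefficients depending on $(x,w,\partial w)$. All coefficients are smooth for $x\in\mathring\Sigma$. Interior Schauder theory gives $w\in C^\infty(\mathring\Sigma)$.

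\step2{Improving the weight}
Let $D$ be smooth. Then $f_1:=f+V$ is smooth on $\Sigma$, and the coefficients in \eqref{eq:w} are smooth up to the boundary. The functions $a^{ijkl}(x,0,0)$ are the leading coefficients of $\Delta_{f_1}^2$.

Suppose that $w\in\Lambda^4_\delta$ for some $\delta\in(1,2)$. Then $a(x,w,\partial w)-a(x,0,0)\in\Lambda^0_{\delta-1}$ and $\mathcal R\in\Lambda^0_{2\delta-5}$. Consequently
\begin{equation}\label{eq:gain}
\Delta_{f_1}^2w\in\Lambda^0_{2\delta-5}.
\end{equation}
The operator $\Delta_{f_1}^2$ satisfies the assumptions of Proposition~\ref{prop:lin}. Let $\delta\le\delta'<2$ with $\delta'\le2\delta-1$. Surjectivity for the weight $\delta'$ and injectivity for the weight $\delta$ give $w\in\Lambda^4_{\delta'}$. Starting from $\delta=1+\alpha$ and iterating, we obtain $w\in\Lambda^4_\delta$ for every $\delta<2$.

\step3{Smoothness up to the boundary}
Now $w\in W^{2,2}_0(\Sigma)$, and \eqref{eq:gain} shows that $d\cdot\Delta_{f_1}^2w\in L^p$ for every $p<\infty$. By Hardy's inequality, $\Delta_{f_1}^2w\in W^{-1,p}$. The $L^p$-theory of the clamped problem \cite{ADN,GGS} gives $w\in W^{3,p}(\Sigma)$ for every $p<\infty$.

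Thus \eqref{eq:w} can be written as $\partial_{ij}(a^{ijkl}\partial_{kl}w)=h$, where $a^{ijkl}\in C^{1+\beta}$ for every $\beta<1$ and $h\in L^p$ for every $p<\infty$. Schauder theory in divergence form \cite{ADN,GGS} yields $w\in C^{3+\beta}(\Sigma)$. Then $a^{ijkl}\in C^{2+\beta}$ and $h\in C^\beta$, so $w\in C^{4+\beta}(\Sigma)$. Repeating this step gives $w\in C^\infty(\Sigma)$.
\end{proof}

\subsection{Smooth Boundary Data}

Fix $\alpha\in(0,\frac12)$. For an open ball $U$ and $n\in\N$, consider the set of all $D\in\D^\alpha$ for which \eqref{eq:W} has a solution $f\in\Hc\cap C^{1+\alpha}(\Sigma)\cap C^\infty(\mathring\Sigma)$ with $\W(f;U)>n$, and with $f\in C^\infty(\Sigma)$ if $D$ is smooth. Let $\Oc(U,n)$ be the interior of this set in $\D^\alpha$.

Let $f$ be one of the immersions provided by Proposition~\ref{prop:dense}. For $D$ near $\Tr f$, the solution $f_D$ of Proposition~\ref{prop:stable} is $C^1$-close to $f$, so it lies in $\Hc$. By Fatou's lemma it satisfies $\W(f_D;U)>n$. Hence $\Tr f\in\Oc(U,n)$, and we conclude:
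\begin{equation}\label{eq:key}
\text{every balanced $D\in\D^\infty$ is a $C^\infty$-limit of data in $\Oc(U,n)\cap\D^\infty$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Nondegenerate critical points persist under small perturbations, so $\U$ is open in $\D^\infty$. In particular, $\U$ is a Baire space.

Any smooth immersion in $\Hc$ can be made injective on $\partial\Sigma$ by a $C^\infty$-small perturbation. By Lemma~\ref{lem:balance}, its trace is then a limit in $C^{1+\alpha}\times C^\alpha$ of smooth data whose potentials have a nondegenerate critical point. By Lemma~\ref{lem:ext}, these data eventually belong to $\D^\infty$, and hence to $\U$. Thus $\U$ is dense in $\D^\alpha$.

Each set $\Oc(U,n)\cap\U$ is open in $\U$, and it is dense in $\U$ by \eqref{eq:key}. Any one of these sets gives (a). Their intersection over all $n$ and all balls with rational centre and radius is a dense $G_\delta$-set. For a datum in this intersection, $\W(f;U)$ is unbounded over the solutions, for every open ball $U$.

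If $\overline U$ does not meet $\gamma(\partial\Sigma)$, then $f^{-1}(\overline U)$ is a compact subset of $\mathring\Sigma$, so $\W(f;U)$ is finite. This number is invariant under reparametrization, so there are infinitely many distinct solutions. Every open set contains such a ball, and hence meets a solution. This proves (b).
\end{proof}

\subsection{H\"older Boundary Data}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sets $\Oc(U,n)$ are open in $\D^\alpha$ by definition. By \eqref{eq:key}, the closure of each of them contains $\U$, which is dense in $\D^\alpha$ by Theorem~\ref{thm:smooth}. So every $\Oc(U,n)$ is open and dense, and (a) holds with $\Oc:=\Oc(U,1)$ for any ball $U$.

By Baire's theorem, the intersection of the sets $\Oc(U,n)$ over all $n$ and all balls with rational centre and radius is a dense $G_\delta$-subset of $\D^\alpha$. The last paragraph of the preceding proof uses only interior smoothness of the solutions, and it gives (b).
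\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADN} S.~Agmon, A.~Douglis, L.~Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959), 623--727.
\bibitem{AFL} A.~Alarc\'on, F.~Forstneri\v c, F.~J.~L\'opez, \emph{Minimal Surfaces from a Complex Analytic Viewpoint}, Springer, 2021.
\bibitem{AL} A.~Alarc\'on, F.~J.~L\'opez, Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces, \emph{Anal. PDE} 15 (2022), 859--890.
\bibitem{BK} M.~Bauer, E.~Kuwert, Existence of minimizing Willmore surfaces of prescribed genus, \emph{Int. Math. Res. Not.} 2003, 553--576.
\bibitem{Bi} E.~Bishop, Subalgebras of functions on a Riemann surface, \emph{Pacific J. Math.} 8 (1958), 29--50.
\bibitem{BS} S.~Blatt, M.~Schlierf, A new localization approach for Willmore flows: Asymptotic analysis for the Dirichlet problem, arXiv:2610.26602 (2026).
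\bibitem{Br1} R.~Bryant, A duality theorem for Willmore surfaces, \emph{J. Differential Geom.} 20 (1984), 23--53.
\bibitem{Br2} R.~Bryant, Surfaces in conformal geometry, \emph{Proc. Sympos. Pure Math.} 48 (1988), 227--240.
\bibitem{DPR} F.~Da Lio, F.~Palmurella, T.~Rivi\`ere, A resolution of the Poisson problem for elastic plates, \emph{Arch. Ration. Mech. Anal.} 236 (2020), 1593--1676.
\bibitem{Da} A.~Dall'Acqua, Uniqueness for the homogeneous Dirichlet Willmore boundary value problem, \emph{Ann. Global Anal. Geom.} 42 (2012), 411--420.
\bibitem{DFGS} A.~Dall'Acqua, S.~Fr\"ohlich, H.-Ch.~Grunau, F.~Schieweck, Symmetric Willmore surfaces of revolution satisfying arbitrary Dirichlet boundary data, \emph{Adv. Calc. Var.} 4 (2011), 1--81.
\bibitem{DGR} K.~Deckelnick, H.-Ch.~Grunau, M.~R\"oger, Minimising a relaxed Willmore functional for graphs subject to boundary conditions, \emph{Interfaces Free Bound.} 19 (2017), 109--140.
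\bibitem{Ei} S.~Eichmann, Nonuniqueness for Willmore surfaces of revolution satisfying Dirichlet boundary data, \emph{J. Geom. Anal.} 26 (2016), 2563--2590.
\bibitem{GGS} F.~Gazzola, H.-Ch.~Grunau, G.~Sweers, \emph{Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, 2010.
\bibitem{Gu} B.~Gulyak, Graphical Willmore problems with low-regularity boundary and Dirichlet data, arXiv:2509.21018 (2025).
\bibitem{IMN} K.~Irie, F.~C.~Marques, A.~Neves, Density of minimal hypersurfaces for generic metrics, \emph{Ann. of Math.} 187 (2018), 963--972.
\bibitem{KS} R.~Kusner, N.~Schmitt, The spinor representation of surfaces in space, arXiv:dg-ga/9610005 (1996).
\bibitem{Lo} F.~J.~L\'opez, Uniform approximation by complete minimal surfaces of finite total curvature in $\R^3$, \emph{Trans. Amer. Math. Soc.} 366 (2014), 6201--6227.
\bibitem{Ni} J.~C.~C.~Nitsche, Boundary value problems for variational integrals involving surface curvatures, \emph{Quart. Appl. Math.} 51 (1993), 363--387.
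\bibitem{NP} M.~Novaga, M.~Pozzetta, Connected surfaces with boundary minimizing the Willmore energy, \emph{Math. Eng.} 2 (2020), 527--556.
\bibitem{Pa} B.~Palmer, Uniqueness theorems for Willmore surfaces with fixed and free boundaries, \emph{Indiana Univ. Math. J.} 49 (2000), 1581--1601.
\bibitem{Pi} U.~Pinkall, Regular homotopy classes of immersed surfaces, \emph{Topology} 24 (1985), 421--434.
\bibitem{Ro} H.~L.~Royden, Function theory on compact Riemann surfaces, \emph{J. Analyse Math.} 18 (1967), 295--327.
\bibitem{Sc} R.~Sch\"atzle, The Willmore boundary problem, \emph{Calc. Var. Partial Differential Equations} 37 (2010), 275--302.
\bibitem{Si} L.~Simon, Existence of surfaces minimizing the Willmore functional, \emph{Comm. Anal. Geom.} 1 (1993), 281--326.
\bibitem{Sm} S.~Smale, On the Morse index theorem, \emph{J. Math. Mech.} 14 (1965), 1049--1055.
\bibitem{Ta} I.~A.~Taimanov, The Moutard transformation of two-dimensional Dirac operators and M\"obius geometry, \emph{Math. Notes} 97 (2015), 124--135.
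\end{thebibliography}

\end{document}
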